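\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Blow-up for the two-phase Navier-Stokes equations]
{On the two-phase Navier-Stokes equations with contact points:
blow-up from small smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
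We study a circular drop attached to the wall of a plane container and surrounded by a less viscous fluid, in the absence of surface tension and external forces. For any two distinct viscosities we show that arbitrarily small initial velocities of class $C_c^\infty$ can lead to blow-up in finite time. We find the threshold between global existence and blow-up, and we prove that the contact angle stays constant up to the singular time and then jumps across the critical value $\pi/4$.
\end{abstract}
\maketitle

{\small\noindent
{\bf Mathematics Subject Classification (2020):}
Primary: 35R35. Secondary: 35B44, 35Q30, 76D03, 76T06.\\
{\bf Key words:} Navier-Stokes equations, viscosity jump, contact angle, blow-up.}

\section{Introduction and Main Results}

A single viscous incompressible fluid in two dimensions never develops singularities. In this paper we show that two such fluids can do so.

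Let $\Omega$ be a bounded, simply connected $C^\infty$-domain in the upper half-plane which contains the half-disc $\{z=(x,y):|z|<3,\ y>0\}$. At time $t$ the first fluid forms a drop $\Omega_1(t)$ on the flat part of the wall, and the second one fills $\Omega_2(t)=\Omega\setminus\overline{\Omega_1(t)}$. The interface $\Gamma(t)$ has unit normal $\nu$, unit tangent $\tau$, curvature $H$ and normal velocity $V_\Gamma$. The density $\rho$ and the viscosity $\mu$ take constant values $\rho_i,\mu_i>0$ in $\Omega_i(t)$. With
\[
D(u)=\nabla u+(\nabla u)^{\sf T},\qquad S(u,q)=\mu D(u)-qI,
\]
and with $[\![\cdot]\!]$ for the jump across $\Gamma(t)$, the equations of motion are
\begin{equation}\label{NS}
\left\{
\begin{aligned}
\rho\big(\partial_tu+(u|\nabla)u\big)-\dv S(u,q)&=0 &&\text{in } \Omega\setminus\Gamma(t)\\
\dv u&=0 &&\text{in } \Omega\setminus\Gamma(t)\\
-[\![S(u,q)\nu]\!]&=\sigma H\nu &&\text{on } \Gamma(t)\\
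[\![u]\!]=0,\quad V_\Gamma&=(u|\nu) &&\text{on } \Gamma(t)\\
u&=0 &&\text{on } \partial\Omega\\
u(0)=u_0,\quad \Gamma(0)&=\Gamma_0 .
\end{aligned}
\right.
\end{equation}
Except in Corollary~\ref{co:sigma} we take $\sigma=0$. By the no-slip condition, the end points of $\Gamma(t)$ do not move.

We call $u$ a {\em Lipschitz solution} on $[0,t_0]$ if it is solenoidal,
\[
u\in L_\infty(0,t_0;L_2)\cap L_2(0,t_0;H^1_0)\cap L_1(0,t_0;W^1_\infty),
\]
the sets $\Omega_i(t)$ are carried by its flow, and
\begin{multline}\label{weak}
\int_0^{t_0}\!\!\int_\Omega\Big(\rho\big(u\,\big|\,\partial_tw+(u|\nabla)w\big)-\frac\mu2D(u):D(w)\Big)
+\int_\Omega\rho(0)(u_0|w(0))\\
=\sigma\int_0^{t_0}\!\!\int_{\Gamma(t)}(\tau|\partial_\tau w)
\end{multline}
for all solenoidal $w\in C_c^\infty([0,t_0)\times\Omega)$.

Let $\Sigma_\theta$ be the circular cap which meets the wall at $P_\pm=(\pm1,0)$ with interior angle $\theta$. Our reference configuration is $\Omega_1^*=\Sigma_{\pi/4}$, with corresponding $\Omega_2^*$, $\Gamma_*$, $\rho_*$ and $\mu_*$. We consider the initial data
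\begin{equation}\label{data}
\Omega_1(0)=\Sigma_{\pi/4-\alpha},\qquad u_0=\alpha v_0,\qquad
v_0\in C_c^\infty(\Omega_2^*,\R^2),\quad \dv v_0=0,
\end{equation}
where $\alpha>0$ is small. Their fate is decided by the solution $v$ of the linear problem with fixed interface,
\begin{equation}\label{linear}
\rho_*\partial_tv-\dv(\mu_*D(v))+\nabla q=0,\quad \dv v=0\ \text{ in }\Omega,
\quad v|_{\partial\Omega}=0,\quad v(0)=v_0 .
\end{equation}
We shall see that the outward shear rates at the contact points,
\[
g_\pm(t):=\pm\,\partial_yv_1(t,P_\pm),
\]
exist and are smooth in $t$. We set $G_\pm(t):=\int_0^tg_\pm$ and $G:=\max(G_+,G_-)$.

\begin{theorem}\label{th:main}
Let $\mu_1>\mu_2>0$, $\rho_1,\rho_2>0$ and $\sigma=0$, and consider \eqref{NS} with the data \eqref{data}.

\smallskip\noindent
{\rm (I)} If $\sup_{t\ge0}G(t)<4$, then for all sufficiently small $\alpha>0$ there is a unique global Lipschitz solution, and $\nabla u\in L_1(0,\infty;L_\infty)$.

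\smallskip\noindent
{\rm (II)} Suppose that $G$ reaches the value $4$ for the first time at $T<\infty$, and that $g_\pm(T)>0$ whenever $G_\pm(T)=4$. Then for all sufficiently small $\alpha>0$ there is a time $T_\alpha$, with $T_\alpha\to T$ as $\alpha\to0$, such that the following holds.
\begin{itemize}
\item[(a)] There is a unique Lipschitz solution on $[0,t]$ for each $t<T_\alpha$. The interface $\Gamma(t)$ is of class $C^{1,\beta}$ up to its end points, with $\beta=\beta(\alpha)>0$, and both contact angles equal $\pi/4-\alpha$.
\item[(b)] As $t\uparrow T_\alpha$, $\Gamma(t)$ converges to an embedded Lipschitz arc. For at least one contact point $P$, and all points $z$ of this arc near $P$, the interior angle between the wall and the chord $Pz$ differs from $\pi/4+\alpha$ by at most $2\alpha^{5/4}$.
\item[(c)] The velocity gradient blows up:
\[
\lim_{t\uparrow T_\alpha}\|\nabla u(t)\|_{L_\infty(\Omega)}=\infty,
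\qquad
\int_0^{T_\alpha}\|\nabla u(t)\|_{L_\infty(\Omega)}\,dt=\infty .
\]
\end{itemize}

\noindent
{\rm (III)} Every open disc in $\Omega_2^*$ contains the support of a field $v_0$ satisfying the hypothesis of {\rm (II)}.
\end{theorem}

As a consequence, the Lipschitz estimates for the problem with surface tension cannot be uniform in $\sigma$, even for small smooth data.

\begin{corollary}\label{co:sigma}
Fix data as in Theorem~\ref{th:main}\,{\rm(II)}. Let $u_k$ be Lipschitz solutions on $[0,T_\alpha]$ with these data and with surface tensions $\sigma_k\to0$, bounded in $L_\infty(L_2)\cap L_2(H^1_0)$. Then $\int_0^{T_\alpha}\|\nabla u_k\|_{L_\infty}dt\to\infty$.
\end{corollary}

\begin{remarks}
(a) The condition $\mu_1>\mu_2$ only specifies which fluid forms the drop. Hence blow-up occurs for every pair of distinct viscosities, however close they are, and for all densities. The container is smooth, the initial interface is a circular arc, and $u_0$ tends to zero in every $C^k$-norm as $\alpha\to0$.

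\smallskip\noindent
(b) The critical angle $\pi/4$, the threshold $4$, and the rule that the angle jumps from $\pi/4-\alpha$ to approximately $\pi/4+\alpha$ do not depend on the material parameters.

\smallskip\noindent
(c) If $\rho_1\ne\rho_2$, our solutions solve the inhomogeneous Navier-Stokes equations for any viscosity law with $\mu(\rho_i)=\mu_i$. By uniqueness and (II)(c), no weak solution with the same data has a velocity in $L_1(0,T_\alpha;W^1_\infty)$.

\smallskip\noindent
(d) The contact with the wall is essential for our proof. The exponent $\beta$ comes from the corner between interface and wall, and it is of order $\alpha$. We do not decide whether a smooth closed interface in the interior can become singular, nor do we obtain blow-up for $\sigma>0$.
\end{remarks}

Let us place these results in the context of earlier work. For $\sigma>0$, Pr\"uss and Simonett \cite{PS10} proved local well-posedness near a flat interface and showed that the interface becomes real analytic instantaneously. K\"ohne, Pr\"uss and Wilke \cite{KPW13} showed that solutions in a container converge to equilibrium as long as they do not develop singularities. For $\sigma=0$, local solutions and small global solutions were constructed by Denisova \cite{De07} and by Saito, Shibata and Zhang \cite{SSZ20}. In all of these papers the interface stays away from the wall.

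Global weak solutions for $\sigma=0$ are due to Lions \cite{Li96} and to Nouri and Poupaud \cite{NP95}, and Lions asked whether the regularity of a density patch persists. In two dimensions and for constant viscosity the answer is positive; see \cite{DM19,GG18,LZ19}. For a viscosity jump, global regularity is known if the jump is small, by the work of Paicu and Zhang \cite{PZ20} and of Gancedo and Garc\'ia-Ju\'arez \cite{GG23}. Liao and Zimmermann \cite{LZ24} allow large jumps under a smallness condition on the data, and they record the general case as an open problem. Theorem~\ref{th:main} shows that, once the interface meets the wall, global regularity fails for arbitrarily small jumps and velocities.

For one viscous fluid with a free surface, singularities caused by self-intersection were found in \cite{CCFGG19,CS19}, and with surface tension in \cite{GiGu26}. We know of no published example of blow-up for a plane incompressible flow in which density and viscosity are everywhere bounded between positive constants.

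Several ideas that we use have precedents for other equations. Boundaries and corners were used to produce singularities of inviscid flows by Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ16} and by Elgindi and Jeong \cite{EJ20}. The reduction to a solvable model by means of a slow dependence on the scale is inspired by Elgindi \cite{El21}. The closest phenomenon known to us was found by King, Lacey and V\'azquez \cite{KLV95} for Hele-Shaw flow, where acute corners persist for a waiting time and then change their angle abruptly. In contrast to that problem, \eqref{NS} has no comparison principle. Singular exponents in wedges of two fluids were computed in \cite{AD93}, and our wedge analysis follows Kondratiev \cite{Ko67}.

The mechanism is as follows. Let $\pi/4+\ph$ be the angle of the interface and $\gamma$ the shear rate, both observed at distance $e^{-\xi}$ from a contact point. The shear turns the interface, and an angle above $\pi/4$ amplifies the shear from one scale to the next. To leading order,
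\[
\partial_t\ph=\gamma/2,\qquad \partial_\xi\gamma=c\,\ph\gamma,\qquad \ph|_{t=0}=-\alpha,
\]
with $c>0$. Integration in time gives the Riccati equation
\[
\partial_\xi\ph=\tfrac c2(\ph^2-\alpha^2).
\]
As long as $\ph<\alpha$ at large scales, its solution tends to $-\alpha$ as $\xi\to\infty$. When $\ph$ reaches $\alpha$, it does so at all scales at once, and beyond that there is no bounded solution. We prove a discrete form of these relations for the full system, with errors that are uniform over all scales and up to the singular time.

The paper is organized as follows. In Section 2 we pass to Lagrangian coordinates. Sections 3 and 4 treat the stationary Stokes problem, first in the critical wedge and then near a contact point. Section 5 contains local well-posedness and the control of inertia. The main results are proved in Section 6.

\section{Reduction to a Fixed Domain}

We write $\|\cdot\|_p$ for the norm of $L_p(\Omega)$, $(\cdot,\cdot)$ for the inner product of $L_2(\Omega)$, and $\VV$ for the solenoidal fields in $H^1_0(\Omega)$. Unless indicated otherwise, constants $c,C$ depend only on $\Omega$, $\rho_i$, $\mu_i$ and $v_0$.

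Near a contact point we use coordinates centered at that point, reflected in the case of $P_+$, so that the drop lies on the positive $x$-axis. The associated polar coordinates are $(r,\theta)$. Let
\[
B_j=\{r<2^{-j},\ y>0\},\qquad A_j=B_j\setminus \overline{B_{j+2}}\quad(j\ge1),
\]
and $A_0=\{z\in\Omega:|z-P_\pm|>1/4\}$. Every statement involving an index $j$ is meant for both contact points. Given a decomposition of $\Omega$ into phases $\Omega_1,\Omega_2$, we set
\[
|w|_j:=\|w\|_{L_\infty(A_j)}+2^{-j/2}\max_{i=1,2}\,[w]_{C^{1/2}(A_j\cap\Omega_i)} .
\]
For Lagrangian quantities the phases are $\Omega_i^*$, and for Eulerian ones they are the current phases.

For small $\eps\ge0$ let $\cX(\eps)$ be the set of Lipschitz maps $X$ with
\[
X={\rm id}\ \text{ on }\partial\Omega,\qquad \sup_j|\nabla X-I|_j\le\eps .
\]
Such a map is a bi-Lipschitz homeomorphism of $\overline\Omega$, and it defines the phases $X(\Omega_i^*)$. In $B_0$ the interface $X(\Gamma_*)$ is a polar graph
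\begin{equation}\label{polar}
\theta=\pi/4+\ph(r),\qquad |\ph(r)|+r|\ph'(r)|\le C(\eps+r).
\end{equation}
By the chain rule,
\begin{equation}\label{chain}
|\nabla(u\circ X)|_j\le C\sum_{|i-j|\le1}|\nabla u|_i .
\end{equation}

Let $k_\alpha(x)$ be the height function of the circle bounding $\Sigma_{\pi/4-\alpha}$. The quotient $k_\alpha/k_0$ is smooth near $[-1,1]$. With a cut-off $\chi$ that equals $1$ near $\overline{\Omega_1^*}$, the map
\[
X_0(x,y)=\big(x,\ y+y\chi(x,y)(k_\alpha(x)/k_0(x)-1)\big)
\]
belongs to $\cX(C\alpha)$ and takes $\Omega_1^*$ to $\Omega_1(0)$. We choose $\chi$ so that $X_0={\rm id}$ near the support of $v_0$. Let $m:=\rho_*\det\nabla X_0$.

Next we remove the dependence of the divergence constraint on $X$. Let $\mathcal S$ be Bogovskii's right inverse of the divergence. For $1<p<\infty$ it maps $L_p$-functions of mean zero boundedly into $W^1_{p,0}$, and $Q:=\mathcal S\dv$ extends to a bounded operator on $L_p$; see \cite[Section III.3]{Ga11}. Let $a={\rm cof}\,\nabla X$, which in the plane is linear in $\nabla X$. By Piola's identity $\dv(a^{\sf T}U)=a:\nabla U$, and this expression vanishes if and only if $U\circ X^{-1}$ is solenoidal. Put
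\[
RU:=U+Q\big((a-I)^{\sf T}U\big)=U+\mathcal S\big((a-I):\nabla U\big),\qquad M:=R^{-1}.
\]
For $p\in[4/3,4]$, the operators $R-I$ and $M-I$ have norm at most $C\|\nabla X-I\|_\infty$ on $L_p$ and on $W^1_{p,0}$. Since $\dv RU=a:\nabla U$, the admissible Lagrangian velocities form the space $M\VV$. If $X$ depends on time, and a prime denotes $\partial_t$, then
\begin{equation}\label{Mprime}
\begin{gathered}
R'U=Q(a'^{\sf T}U)=\mathcal S(a':\nabla U),\\
M'=-MR'M,\qquad M''=2MR'MR'M-MR''M .
\end{gathered}
\end{equation}
Finally, let
\[
\fa(U,w):=\frac12\int_\Omega\mu\,D(U\circ X^{-1}):D(w\circ X^{-1}),\qquad \mu=\mu_*\circ X^{-1}.
\]
This form is coercive on $H^1_0$ by Korn's inequality.

Let $X(t)$ be the flow of $u$ composed with $X_0$, and $U=u\circ X$. As long as $\|\nabla X-I\|_\infty$ is small, a change of variables shows that \eqref{weak} with $\sigma=0$ is equivalent to $X'=U$ together with
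\begin{equation}\label{Lag}
U(t)\in M(t)\VV,\qquad (mU',Mw)+\fa(U,Mw)=0\quad\text{for all } w\in\VV .
\end{equation}
Here $(mU',Mw)$ stands for $\frac d{dt}(mU,Mw)-(mU,M'w)$. In terms of $W=RU\in\VV$ this reads
\begin{equation}\label{LagW}
(\cB W',w)+\fc(W,w)=0,
\end{equation}
where $(\cB W,w):=(mMW,Mw)$ and $\fc(W,w):=(mM'W,Mw)+\fa(MW,Mw)$.

\section{The Two-Phase Stokes Problem in the Critical Wedge}

In this section the domain is the upper half-plane, with viscosity $\mu^0=\mu_1$ for $0<\theta<\pi/4$ and $\mu^0=\mu_2$ for $\pi/4<\theta<\pi$. We write a solenoidal field which vanishes on the wall as $\nabla^\perp\psi=(-\partial_y\psi,\partial_x\psi)$, with $\psi=\partial_y\psi=0$ on the wall. With $\ell=\log r$, $\psi=r\Psi(\ell,\theta)$ and $\tilde\psi=r\tilde\Psi(\ell,\theta)$, the viscous form is
\begin{equation}\label{form}
\begin{aligned}
\fb(\psi,\tilde\psi)&:=\frac12\int\mu^0D(\nabla^\perp\psi):D(\nabla^\perp\tilde\psi)\\
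&=\iint\mu^0\big[(\Psi_{\theta\theta}+\Psi-\Psi_{\ell\ell})
(\tilde\Psi_{\theta\theta}+\tilde\Psi-\tilde\Psi_{\ell\ell})
+4\Psi_{\ell\theta}\tilde\Psi_{\ell\theta}\big]\,d\theta\,d\ell .
\end{aligned}
\end{equation}
Therefore $\psi=r^{1+\lambda}h(\theta)$ solves the homogeneous Stokes problem for $r>0$ if and only if $h\in H^2_0(0,\pi)$ lies in the kernel of
\[
\fp_\lambda(h,k):=\int_0^\pi\mu^0\big[(h''+(1-\lambda^2)h)(\bar k''+(1-\lambda^2)\bar k)-4\lambda^2h'\bar k'\big]\,d\theta .
\]
The following lemma identifies $\pi/4$ as the critical angle for every ratio $\mu_1/\mu_2>1$.

\begin{lemma}\label{le:pencil}
In the strip $|{\rm Re}\,\lambda|\le1$, the form $\fp_\lambda$ has a nontrivial kernel only for $\lambda=\pm1$. These eigenvalues are algebraically simple, with eigenfunction $h_0=\sin^2\theta$.
\end{lemma}

\begin{proof}
(i) With $w=h'$ we have $\fp_1(h,h)=\int\mu^0(|w'|^2-4|w|^2)=:\mathfrak q(w,w)$, where $w\in H^1_0(0,\pi)$ and $\int w=0$. The derivative of $w_0=h_0'=\sin2\theta$ vanishes at $\pi/4$. Hence $w_0$ is a Dirichlet eigenfunction of $-(\mu^0w')'=\Lambda\mu^0w$ with $\Lambda=4$. As it has exactly one interior zero, $4$ is the second eigenvalue. Thus a subspace of $H^1_0$ on which $\mathfrak q\le0$ has dimension at most two.

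Consider the nonnegative function
\[
w_1=\frac{1-\cos2\theta}{\mu^0}+\Big(\frac1{\mu_2}-\frac1{\mu^0}\Big)\sin2\theta .
\]
Both $w_1$ and $\mu^0w_1'$ are continuous at $\pi/4$, and $(\mu^0w_1')'+4\mu^0w_1=4$. So $\mathfrak q(w,w_1)=-4\int w$ for $w\in H^1_0$, and in particular $\mathfrak q(w_1,w_1)<0$. If $\int w=0$ and $\mathfrak q(w,w)\le0$, then $\mathfrak q\le0$ on the span of $w,w_0,w_1$, and $w$ must be a multiple of $w_0$. We conclude that $\fp_1\ge0$, with kernel spanned by $h_0$.

(ii) Let $\|\cdot\|$ be the norm of $L_2(\mu^0d\theta)$. For $0\ne h\in H^2_0$, an integration by parts gives
\[
\|h'\|^2-\|h\|^2=\|\sin\theta\,(h/\sin\theta)'\|^2+(\mu_1-\mu_2)|h(\pi/4)|^2>0 .
\]
Let $h$ be an eigenfunction for $\lambda$ with $\|h\|=1$. Put
\[
b_1={\rm Re}\int\mu^0(h''+h)\bar h+2\|h'\|^2,\qquad b_2=\|h''+h\|>0 .
\]
Then $\fp_\zeta(h,h)=\zeta^4-2b_1\zeta^2+b_2^2$ for all $\zeta\in\mathbb C$, and $b_1+b_2\ge2\|h'\|^2>2$. It follows that $\lambda\neq0$ and
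\[
\lambda+b_2/\lambda=\pm2k,\qquad k:=\sqrt{(b_1+b_2)/2}>1 .
\]
If $\lambda$ is not real, then $|{\rm Re}\,\lambda|=k>1$. If $\lambda\in(0,1]$, then the other positive root of $\zeta\mapsto\fp_\zeta(h,h)$ is $b_2/\lambda=2k-\lambda>1$. For $\lambda<1$ this gives $\fp_1(h,h)<0$, contrary to (i). For $\lambda=1$ it shows that the root is simple, which excludes a Jordan chain. Since $\fp_{-\lambda}=\fp_\lambda$, the proof is complete.
\end{proof}

The eigenvalues $1$ and $-1$ correspond to the shear flow and to its dual,
\[
\nabla^\perp(y^2/2)=(-y,0)=:Ez,\qquad \psi^*:=\sin^2\theta .
\]

\begin{proposition}\label{pro:cone}
There is $\delta\in(0,1/8]$ with the following property. If $w\in H^1(B_0)$ vanishes on the wall and solves the homogeneous Stokes problem with viscosity $\mu^0$ in $B_0$, then for some $\gamma\in\R$
\[
2^k\|\nabla w-\gamma E\|_{L_2(B_k)}\le C2^{-3\delta k}\|\nabla w\|_{L_2(B_0)},\qquad k\ge1 .
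\]
\end{proposition}

\begin{proof}
Multiply the stream function by a radial cut-off that equals $1$ on $B_1$. The resulting $\Psi$ lies in $H^2_0(\R\times(0,\pi))$. It solves the equation associated with \eqref{form}, with a right-hand side in $H^{-2}$ that has compact support in $\ell$ and norm at most $C\|\nabla w\|_{L_2(B_0)}$. The Laplace transform in $\ell$ turns this into an equation for $\fp_\lambda$ with entire right-hand side.

For $\lambda=i\omega$ and large $|\omega|$, the form $\fp_\lambda$ is coercive with respect to $\|h''\|^2+\omega^2\|h'\|^2+\omega^4\|h\|^2$, and a bounded real part of $\lambda$ adds only terms of lower order. Hence the Fredholm family $\fp_\lambda$ has a meromorphic inverse, with finitely many poles in each vertical strip and with uniform bounds in these norms for large $|\omega|$. By Lemma~\ref{le:pencil}, $\lambda=1$ is the only pole in $0\le{\rm Re}\,\lambda\le1+3\delta$ if $\delta$ is small, and it is simple. We move the line of integration from ${\rm Re}\,\lambda=0$ to ${\rm Re}\,\lambda=1+3\delta$. By Plancherel's theorem, $e^{-(1+3\delta)\ell}(\Psi-\gamma e^\ell h_0/2)$ is bounded in $H^2$ by $C\|\nabla w\|_{L_2(B_0)}$ for some $\gamma$. This implies the assertion.
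\end{proof}

We use the dual solution to measure the shear rate at scale $2^{-j}$. Fix a smooth function $\zeta(r)$ with $\zeta=1$ for $r\le1/2$ and $\zeta=0$ for $r\ge1$. Put $\zeta_j=\zeta(2^j\cdot)$ and $\eta_j=\zeta_j-\zeta_{j+1}$. For $u=\nabla^\perp\psi$ we define $\gamma_0=0$ and
\begin{equation}\label{gamma}
\gamma_j=\gamma_j(u):=\frac1{2b}\big[\fb(\zeta_j\psi,\psi^*)-\fb(\psi,\zeta_j\psi^*)\big],\qquad j\ge1,
\end{equation}
where
\[
b:=\int_0^\pi\mu^0(h_0h_0''+2h_0'^2)\,d\theta=\frac\pi8(\mu_1+3\mu_2)+\frac12(\mu_1-\mu_2).
\]
The two integrands in \eqref{gamma} cancel outside $A_j$, and the integrals are taken over $A_j$. By Poincar\'e's inequality,
\begin{equation}\label{gamma-bound}
|\gamma_j(u)|\le C2^j\|\nabla u\|_{L_2(A_j)} .
\end{equation}
For $\psi=y^2/2$, the difference of the integrands in the variables of \eqref{form} is $-2\mu^0(h_0h_0''+2h_0'^2)\,\partial_\ell\zeta_j$. Thus $\gamma_j(Ez)=1$. Moreover $\fb(\eta_j\psi,\psi^*)=0$, because $\psi^*$ is a solution for $r>0$. This gives
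\begin{equation}\label{telescope}
\gamma_{j+1}-\gamma_j=\frac1{2b}\,\fb(\psi,\eta_j\psi^*).
\end{equation}

\section{The Stokes Problem near a Contact Point}

Let $X\in\cX(\eps)$ and $f\in L_2(\Omega)$. In this section we study the weak solution $u\in\VV$ of
\begin{equation}\label{Stokes}
-\dv S(u,q)=f\quad\text{in }\Omega,\qquad \mu=\mu_*\circ X^{-1}.
\end{equation}
Away from the contact points we use the classical local estimates. Consider a region that meets either a smooth piece of the wall or a piece of interface of class $C^{1,1/2}$. On a smaller region one has
\begin{equation}\label{local}
\begin{aligned}
\|\nabla u\|_{L_4}&\le C(\|\nabla u\|_{L_2}+\|f\|_{L_2}),\\
\max_i\|(\nabla u,q-\bar q)\|_{C^{1/2}(\Omega_i)}&\le C(\|\nabla u\|_{L_2}+\|f\|_{L_4}),
\end{aligned}
\end{equation}
where the right-hand sides refer to the larger region and $\bar q$ is the mean value of $q$. They follow by flattening the curve and comparing with the flat problem, whose homogeneous solutions are piecewise smooth; see \cite{GM82} for the method and \cite{DK19} for the $L_p$-theory. After rescaling, \eqref{local} holds uniformly on all the sets $A_j$.

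With $\ph$ from \eqref{polar} we define
\[
\ph_j:=\frac1{\log2}\int_0^\infty(\eta_j-r\eta_j')\,\ph\,\frac{dr}r,
\qquad \kappa:=\frac{(\mu_1-\mu_2)\log2}{b}>0 .
\]
Thus $\ph_j$ is a weighted mean of $\ph$ over $[2^{-j-2},2^{-j}]$, with total weight $1$. Furthermore, let
\[
e_j:=2^j\|\nabla u-\gamma_jE\|_{L_2(B_j)},\qquad
F_j:=2^{-\delta j}\|f\|_2+\sum_{i\ge1}2^{-\delta|i-j|}\|f\|_{L_2(A_i)} .
\]
The inequalities of Young and H\"older yield
\begin{equation}\label{F}
\|(F_j)\|_{\ell_2}\le C\|f\|_2,\qquad F_j\le C2^{-\delta j}\|f\|_4 .
\end{equation}

\begin{proposition}\label{pro:scales}
If $\eps$ is sufficiently small, the solution of \eqref{Stokes} satisfies
\begin{itemize}
\item[(a)] $e_j+|\gamma_{j+1}-\gamma_j|\le C(\eps|\gamma_j|+F_j)$ and $\|\nabla u\|_4\le C\|f\|_2$;
\vspace{1mm}
\item[(b)] $|\nabla u|_j+{\rm osc}_{A_j}q\le C(|\gamma_j|+2^{-\delta j}\|f\|_4)$;
\vspace{1mm}
\item[(c)] $2^j\sup_{A_j}|u-\gamma_jEz|\le C(\eps^{1/2}|\gamma_j|+\eps^{-1/2}2^{-\delta j}\|f\|_4)$ if $\eps>0$;
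\vspace{1mm}
\item[(d)] $|\gamma_{j+1}-\gamma_j-\kappa\ph_j\gamma_j|\le C(\eps^{3/2}|\gamma_j|+F_j)$ for $j\ge1$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) By \eqref{gamma-bound} and $\gamma_j(Ez)=1$ we have
\begin{equation}\label{proj}
e_j\le C2^j\|\nabla u-\gamma E\|_{L_2(B_j)}\ \text{ for all }\gamma\in\R,
\qquad |\gamma_{j+1}-\gamma_j|\le Ce_j .
\end{equation}
Put $\eps_j=\eps+2^{-j}$ and
\[
f_j:=2^{j/2}\|f\|_{L_{4/3}(B_j)}\le C\sum_{i\ge j}2^{(j-i)/2}\|f\|_{L_2(A_i)},\qquad j\ge1 .
\]
Let $\chi(\theta)$ be a cut-off with $\chi(\pi/4)=1$ that vanishes near $0$ and $\pi$. If $\eps_j$ is small, the map $(r,\theta)\mapsto(r,\theta+\ph(r)\chi(\theta))$ preserves the half-discs $B_i$, $i\ge j$, and takes the wedge onto the drop. Its gradient is $I+O(\eps_j)$. In $B_j$ the transformed pair $(\tilde u,\tilde q)$ satisfies
\[
-\dv(\mu^0D(\tilde u))+\nabla\tilde q=\tilde f+\dv N,\qquad \dv\tilde u=d,
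\]
with $|N|+|d|\le C\eps_j(|\nabla\tilde u|+|\tilde q|)$. We normalize $q$ to have mean zero on $B_j$. Then $\|q\|_{L_2(B_j)}\le C(\|\nabla u\|_{L_2(B_j)}+2^{-j}f_j)$.

Extend $\tilde f$ and $N$ by zero, and $d$ with mean zero, to $B_{j-1}$. We subtract from $\tilde u$ the solution of the Dirichlet problem in $B_{j-1}$ with these data, and also $\gamma_jEz$. Proposition~\ref{pro:cone} applies to the remainder, and \eqref{proj} gives
\[
e_{j+k}\le C2^{-3\delta k}e_j+C2^k\big(\eps_j(e_j+|\gamma_j|)+f_j\big).
\]
Fix $k$ such that $C2^{-3\delta k}\le\frac12 2^{-2\delta k}$. For small $\eps$ and large $j$ we obtain $e_{j+k}\le2^{-2\delta k}e_j+C(\eps_j|\gamma_j|+f_j)$. For $j$ in a bounded range we have $e_j+|\gamma_j|\le C\|f\|_2$. Iteration yields
\begin{equation}\label{iterate}
e_n\le C2^{-2\delta n}\|f\|_2+C\sum_{1\le i\le n}2^{-2\delta(n-i)}(\eps_i|\gamma_i|+f_i).
\end{equation}

(ii) Let $e_j^*=\max_{n\le j}2^{-\delta(j-n)}e_n$. By \eqref{proj}, $|\gamma_i|\le|\gamma_j|+C2^{\delta(j-i)}e_j^*$ for $i\le j$. For a small number $\eps'\ge0$ we split $\eps_i\le\eps'+(\eps_i-\eps')_+$ in \eqref{iterate} and use this bound in the first part. The resulting term $C\eps'e_j^*$ can be absorbed, and we find
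\[
e_j\le e_j^*\le C\Big(\eps'|\gamma_j|+F_j+\sum_{i\le j}2^{-\delta(j-i)}(\eps_i-\eps')_+|\gamma_i|\Big).
\]
First let $\eps'$ be a small fixed number and $\eps\le\eps'/2$. Then only boundedly many $i$ contribute to the sum, and \eqref{proj} gives $e_j+|\gamma_j|\le C2^{j/4}\|f\|_2$. By \eqref{local} this implies
\[
\|\nabla u\|_4^4\le C\sum_j2^{-2j}2^{j}\|f\|_2^4\le C\|f\|_2^4 .
\]
Next let $\eps'=\eps$. The sum is now at most $C2^{-\delta j}\|f\|_2$, and (a) follows.

Assertion (b) is a consequence of (a), \eqref{local} and \eqref{F}. For (c) we interpolate the $L_4(A_j)$-norm of $\nabla u-\gamma_jE$ between (a) and (b) and apply Morrey's inequality, noting that $u-\gamma_jEz$ vanishes on the wall.

(iii) We test \eqref{Stokes} with $w_j=\nabla^\perp(\eta_j\psi^*)$. By \eqref{telescope},
\[
2b(\gamma_{j+1}-\gamma_j)=(f,w_j)-\frac12\int_{A_j}(\mu-\mu^0)D(u):D(w_j).
\]
Here $|(f,w_j)|\le CF_j$. The function $\mu-\mu^0$ equals $(\mu_1-\mu_2)\,{\rm sign}\,\ph$ on the set between $\theta=\pi/4$ and $\theta=\pi/4+\ph(r)$, and it vanishes elsewhere. This set has area $O(\eps_j4^{-j})$ in $A_j$. Replacing $u$ by $\gamma_jEz$ therefore causes an error $O(\eps_j^{1/2}e_j)$.

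For $\psi=y^2/2$ and $\tilde\psi=\eta_j\psi^*$, the square bracket in \eqref{form} equals $2(\partial_\ell\eta_j-\eta_j)$ at $\theta=\pi/4$, since $h_0'=1$ and $h_0''=0$ there. Consequently
\[
\gamma_{j+1}-\gamma_j=\kappa\ph_j\gamma_j+O\big(\eps_j^2|\gamma_j|+\eps_j^{1/2}e_j+F_j\big).
\]
Now (d) follows from (a) and $2^{-j/2}|\gamma_j|\le C2^{-j/4}\|f\|_2\le CF_j$.
\end{proof}

From now on $\eps=K\alpha$, where $K\ge1$ will be fixed in Section 6, and $\alpha$ is small depending on $K$. Constants that depend on $K$ are written $C_K$.

\begin{corollary}\label{co:Lip}
Suppose that $X\in\cX(\eps)$ and $\ph_j\le-\alpha/2$ for $j\ge J$. Then, with $\beta=\kappa\alpha/4$ and $q$ of mean zero,
\[
\sup_j2^{\beta j}|\nabla u|_j+\|q\|_\infty\le C(\alpha,J)\|f\|_4 .
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{pro:scales}(d), $|\gamma_{j+1}|\le(1-\beta)|\gamma_j|+C2^{-\delta j}\|f\|_4$ for $j\ge J$. Hence $|\gamma_j|\le C(\alpha,J)2^{-\beta j}\|f\|_4$. We apply part (b) and sum the oscillations of $q$.
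\end{proof}

We close this section with the linear problem \eqref{linear}.

\begin{lemma}\label{le:linear}
The solution $v$ of \eqref{linear} belongs to $C^\infty([0,\infty);\VV)$, and all its time derivatives decay exponentially. The functions $g_\pm$ are smooth, and $g_\pm(t)=\lim_j\gamma_j(v(t))$ uniformly in $t$. Moreover, assertion {\rm(III)} of Theorem~\ref{th:main} holds.
\end{lemma}

\begin{proof}
(i) Problem \eqref{linear} is governed by a positive definite self-adjoint operator. It acts as $-(\mu_2/\rho_2)\Delta$ on solenoidal fields in $C_c^\infty(\Omega_2^*)$, so that $v_0$ lies in the domain of each of its powers. This gives the first claim.

Let $u_f$ solve \eqref{Stokes} for $X={\rm id}$ and $f\in L_4$. By Proposition~\ref{pro:scales}(a) with $\eps=0$, the limit $\gamma_\infty(u_f)=\lim\gamma_j(u_f)$ exists, and $e_j+|\gamma_j-\gamma_\infty|\le C2^{-\delta j}\|f\|_4$. Interpolation with (b) shows that $\nabla u_f\to\gamma_\infty E$ at the contact point. Taking $f=-\rho_*\partial_tv$ we obtain the claims on $g_\pm$.

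(ii) We work at $P_-$. By (i) there is $w^*\in L_{4/3}(\Omega)$ with $\gamma_\infty(u_f)=\int(f|w^*)$ for all $f\in L_4$. Integrating \eqref{linear} in time we get
\[
\int_0^\infty g_-\,dt=\rho_2\int_\Omega(v_0|w^*).
\]
Suppose that this vanishes for all solenoidal $v_0$ supported in a given disc of $\Omega_2^*$. We first show that then $w^*=0$ in $\Omega_2^*$.

Let $w$ and $p$ be smooth and supported away from $\overline{\Omega_1^*}$, with $w$ solenoidal and zero on the wall. For $f=-\mu_2\Delta w+\nabla p$ we have $u_f=w$, and so $\int(f|w^*)=0$. Hence $w^*$ solves the Stokes system in $\Omega_2^*$ and is analytic there. It is irrotational in the disc, and thus in $\Omega_2^*$. Near a flat piece of the wall we can write $w^*=\nabla h$ with $h$ harmonic. Varying $p$ shows that the even reflection of $h$ is harmonic. Varying $w$ then gives $\int\partial_xh\,\partial_yw_1\,dx=0$ on the wall, where $\partial_yw_1$ is arbitrary. So $\nabla h=0$ on a segment, and $w^*=0$ in $\Omega_2^*$.

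To reach a contradiction we construct $f\in L_\infty$, vanishing in $\Omega_1^*$, with $\gamma_\infty(u_f)=1$. The function $(\tau|D(Ez)\nu)$ on $\Gamma_*$ is smooth and vanishes at $P_\pm$. Let $d$ be the distance to the circle containing $\Gamma_*$. Set $\psi=y^2/2$ in $\Omega_1^*$, and
\[
\psi=\chi_0\cdot\big(y^2/2+k\,d^2\chi_1(d/y)\big)\quad\text{in }\Omega_2^* .
\]
Here $\chi_0$ is a cut-off to a small neighborhood of $\overline{\Omega_1^*}$, and $\chi_1$ is a cut-off to a neighborhood of $0$. The smooth function $k$ is chosen on $\Gamma_*$ so that the tangential stress of $\nabla^\perp\psi$ is continuous. It then vanishes at $P_\pm$, and the derivatives of order $n\le3$ of the correction are $O(r^{3-n})$. The jump of the normal stress is smooth and is compensated by a smooth pressure in $\Omega_2^*$. Thus $\nabla^\perp\psi=u_f$ with $f$ as required.

(iii) By (ii) there is $v_0$, supported in the disc, with $\sup G>0$. By Sard's theorem we can choose $c\in(0,\sup G)$ which is a regular value of both $G_+$ and $G_-$. The field $(4/c)v_0$ satisfies the hypothesis of (II).
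\end{proof}

\section{Local Well-Posedness and the Inertial Terms}

We denote by $\EE(t_0)$ the space of all $V:[0,t_0]\to H^1_0$ for which
\[
\|V\|_{\EE(t_0)}:=\|V'\|_{L_\infty(L_2)\cap L_2(H^1)}+\|\nabla V\|_{L_\infty(L_4)}
+\big\|\sup_j|\nabla V|_j\big\|_{L_4(0,t_0)}
\]
is finite. Recall that $L_\infty(L_2)\cap L_2(H^1_0)\hookrightarrow L_4(L_4)$, with a constant independent of $t_0$.

\begin{proposition}\label{pro:local}
Let $X_1\in\cX(\eps/2)$ satisfy $\ph_j\le-3\alpha/4$ for $j\ge J$. Let $U_1=u_1\circ X_1$, where $u_1$ solves \eqref{Stokes} for $X_1$ with a right-hand side $f_1$. There is $t_*=t_*(\alpha,J)>0$ such that, whenever
\[
t_0\le t_*,\qquad \|f_1\|_2\le1,\qquad t_0\|f_1\|_4^4\le1,
\]
problem \eqref{Lag} with $X'=U$ and initial value $(X_1,U_1)$ has a solution $U\in\EE(t_0)$. It satisfies $X(t)\in\cX(\eps)$, $U',W'\in C([0,t_0];L_2)$ and
\begin{equation}\label{decay}
\sup_j2^{\beta j}|\nabla u|_j\in L_4(0,t_0).
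\end{equation}
It is unique among solutions in $L_\infty(L_2)\cap L_2(H^1_0)\cap L_1(W^1_\infty)$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $\alpha$ and $J$. Let $\mathbb B$ be the set of all $V$ with $V(0)=U_1$ and $\|V\|_{\EE(t_0)}\le N$. For large $N$ it contains the constant function $U_1$, by Corollary~\ref{co:Lip}, and it is closed in $L_2(H^1)$. For $V\in\mathbb B$ put $X=X_1+\int_0^tV$. If $t_0$ is small depending on $N$, then $X(t)\in\cX(\eps)$ and $\ph_j(t)\le-\alpha/2$ for $j\ge J$. For this $X$ we solve the linear problem \eqref{LagW}.

(i) Let $n(t)=1+\|\nabla V(t)\|_\infty$. By \eqref{Mprime}, $\|\cB'\|\le Cn$ on $L_2$, and
\[
\begin{aligned}
\fc(w,w)&\ge c\|w\|_{H^1}^2-Cn\|w\|_2^2,\\
|\fc'(W,w)|&\le C\|W\|_{H^1}\big(n\|w\|_{H^1}+n^2\|w\|_2+\|\nabla V'\|_2\|w\|_4\big).
\end{aligned}
\]
For the last term we used that $R''$ maps $L_4$ to $L_{4/3}$ with norm at most $C\|\nabla V'\|_2$. We apply Galerkin's method with a basis containing $W(0)$. The assumption on $U_1$ gives $|\fc(W(0),w)|\le C\|w\|_2$ at $t=0$, so that $\|W'(0)\|_2\le C$. We differentiate \eqref{LagW} and test with $W'$. Using $\|w\|_4^2\le C\|w\|_2\|w\|_{H^1}$, we find for $Y=(\cB W',W')+\|W\|_{H^1}^2$
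\[
Y'+c\|W'\|_{H^1}^2\le C\big(n^2+\|\nabla V'\|_2^{4/3}\big)Y .
\]
The integral of the coefficient is at most $1$ for small $t_0$. We obtain a solution with $W$ bounded in $L_\infty(H^1)$ and $W'$ bounded in $L_\infty(L_2)\cap L_2(H^1)$, independently of $N$. It satisfies
\begin{equation}\label{diff}
((\cB W')',w)+\fc(W',w)+\fc'(W,w)=0
\end{equation}
with $(\cB W')'\in L_2(\VV')$. Hence $W'\in C(L_2)$, and the energy identity holds for \eqref{diff}.

(ii) Let $U=MW$, so that $U'=MW'+M'W$. We have
\[
\|M'W\|_{H^1}\le Cn,\qquad \|M'W\|_2\le C\|\nabla V\|_3\|U\|_6,
\]
and $\|\nabla V-\nabla U_1\|_3\le CNt_0^{1/6}$ by interpolation. For small $t_0$, $U'$ is therefore continuous in $L_2$ and bounded in $L_\infty(L_2)\cap L_2(H^1)$, independently of $N$. At each time $u=U\circ X^{-1}$ solves \eqref{Stokes} with
\begin{equation}\label{force}
f=-(mU'/\det\nabla X)\circ X^{-1}.
\end{equation}
Proposition~\ref{pro:scales}(a), Corollary~\ref{co:Lip} and \eqref{chain} now give \eqref{decay}, a bound for $q$ in $L_4(L_\infty)$, and $\|U\|_{\EE(t_0)}\le C$. We choose $N\ge C$. Then $V\mapsto U$ maps $\mathbb B$ into itself.

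(iii) Let $\bar V\in\mathbb B$, and let $\bar U$, $\bar a$, $\bar q$ be the associated quantities. Put $d=\|V-\bar V\|_{L_2(H^1)}$. Then $\|a-\bar a\|_{L_\infty(L_2)}\le Ct_0^{1/2}d$. For $w\in M\VV$ we have $\bar a:\nabla w=(\bar a-a):\nabla w$, and the equation for $\bar U$ gives
\[
|(m\bar U',w)+\fa(\bar U,w)|\le Ct_0^{1/2}d\,(\|\nabla\bar U\|_\infty+\|\bar q\|_\infty)\|w\|_{H^1}.
\]
The corrector $Z=MQ((a-\bar a)^{\sf T}\bar U)$ satisfies $\bar U-Z\in M\VV$ and $Z(0)=0$. Moreover,
\[
\|Z\|_{L_2(H^1)}+\|Z'\|_{L_1(L_2)+L_2(L_{4/3})}\le Ct_0^{1/2}d .
\]
Indeed, the terms of $Z'$ containing $M'$ or $a'-\bar a'$ lie in $L_1(L_2)$ since $\bar U$ is bounded. The term containing $\bar U'$ lies in $L_2(L_{4/3})$. The energy estimate for $U-\bar U+Z\in M\VV$ now yields
\[
\|U-\bar U\|_{L_2(H^1)}\le Ct_0^{1/2}d .
\]
For small $t_0$ the map is a contraction, and its fixed point is the desired solution.

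(iv) In step (iii) we needed $V$ and $U$ only to lie in the energy class, with $\|\nabla V\|_{L_1(L_\infty)}$ small. Taking for $V=U$ any solution in the stated class gives uniqueness on a short interval. This can be repeated from any time up to which the two solutions agree.
\end{proof}

The constants in Proposition~\ref{pro:local} degenerate as $J\to\infty$. The next estimate does not depend on $J$, since it uses $\nabla u$ only in $L_4$. It is an estimate for the material derivative in the spirit of Hoff \cite{Ho95}.

\begin{proposition}\label{pro:inertia}
There is $c_0>0$ with the following property. Let $U\in\EE(t_0)$ be a solution with the data \eqref{data}, obtained by finitely many applications of Proposition~\ref{pro:local}, and let $X(t)\in\cX(\eps)$ on $[0,t_0]$. Then
\[
\big\|e^{c_0t}(U'-\alpha v')\big\|_{L_\infty(0,t_0;L_2)\cap L_2(0,t_0;H^1)}\le C\eps\alpha,
\]
with $C$ independent of $t_0$ and $K$.
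\end{proposition}

\begin{proof}
Let $Z=W'-\alpha v'$. We have $W(0)=\alpha v_0$ and $\cB=\rho_*+O(\eps)$. Hence \eqref{LagW} at $t=0$ gives $\|Z(0)\|_2\le C\eps\alpha$. By continuity we may assume that the norm of $e^{c_0t}Z$ in $L_\infty(L_2)\cap L_2(H^1)$ is at most $\alpha$, provided we improve this bound to $C\eps\alpha$.

Under this assumption $\|U\|_{H^1}\le C\alpha$. Let $n=\|\nabla U\|_4$. By \eqref{Mprime}, $M'$ has norm at most $Cn$ as a map
\[
L_4\to L_2,\qquad L_2\to L_{4/3},\qquad W^1_{4,0}\to H^1_0,\qquad H^1_0\to W^1_{4/3,0}.
\]
Proposition~\ref{pro:scales}(a) and \eqref{force} give $n\le C\|U'\|_2\le C\|W'\|_2+Cn\alpha$. So $n\le C\alpha e^{-c_0t}$ if $c_0$ is below the decay rate of $v$. We also have $\|U'\|_{H^1}\le C(\|W'\|_{H^1}+n^2)$ and $\|R''U\|_2\le Cn\|U'\|_{H^1}$. Since
\[
\begin{aligned}
\fc'(W,Z)={}&(mM''W,MZ)+(mM'W,M'Z)\\
&+\fa'(U,MZ)+\fa(M'W,MZ)+\fa(U,M'Z),
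\end{aligned}
\]
these bounds yield $|\fc'(W,Z)|\le Cn(n+\|W'\|_{H^1})\|Z\|_{H^1}$. Testing \eqref{diff} with $Z$ we obtain
\[
\begin{aligned}
\tfrac12(\cB Z,Z)'+\fa(MZ,MZ)={}&-\tfrac12(\cB'Z,Z)-\alpha(\cB'v',Z)-(mM'W',MZ)\\
&-\fc'(W,Z)-\alpha\big[(\cB v'',Z)+\fa(Mv',MZ)\big].
\end{aligned}
\]
By the time derivative of \eqref{linear}, the square bracket is $O(\eps e^{-2c_0t}\|Z\|_{H^1})$ for small $c_0$. The right-hand side is therefore at most
\[
C\alpha\|Z\|_{H^1}^2+C\eps\alpha e^{-2c_0t}\|Z\|_{H^1}.
\]
Coercivity gives the improved bound for $e^{c_0t}Z$. Finally, $U'-W'=(M-I)W'+M'W$ obeys the same bound.
\end{proof}

\section{The Nonlinear Problem}

We treat parts (I) and (II) of Theorem~\ref{th:main} together. In case (I) let $t_+=\infty$, and choose $\eta\in(0,1/4)$ with $G\le4-4\eta$. In case (II) we choose $t_-<T<t_+$ close to $T$, and then $\eta\in(0,1/4)$, such that each contact point is of one of the following two types:
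\begin{equation}\label{types}
\begin{aligned}
&\text{type 1:}&& G_\pm\le4-4\eta\ \text{ on }[0,t_+];\\
&\text{type 2:}&& G_\pm\le4-4\eta\ \text{ on }[0,t_-],\quad G_\pm(T)=4,\\
&&& g_\pm\ge\eta\ \text{ and }\ G_\pm\ge3\ \text{ on }[t_-,t_+].
\end{aligned}
\end{equation}

Let $T_\alpha$ be the supremum of all $t_0<t_+$ such that Proposition~\ref{pro:local}, applied finitely many times, yields a solution on $[0,t_0]$ with
\begin{equation}\label{boot}
X(t)\in\cX(\eps)\ \text{ on }[0,t_0],\qquad \sup_j\int_0^{t_0}|\nabla u|_j\,dt\le\eps .
\end{equation}
Note that the supremum stands outside the integral. Since $X_0\in\cX(C\alpha)$ and $\ph(r,0)=-\alpha+O(r)$, we have $T_\alpha>0$ if $K$ is large.

For $t<T_\alpha$ the field $u(t)$ solves \eqref{Stokes} with $f$ from \eqref{force}. By Proposition~\ref{pro:inertia}, $f=f^{(1)}+f^{(2)}$ with
\begin{equation}\label{split}
\|f^{(1)}\|_4\le C\alpha e^{-c_0t},\quad \|f^{(2)}\|_2\le C\eps\alpha e^{-c_0t},
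\quad \|f\|_{L_1(L_4)\cap L_4(L_4)}\le C\alpha .
\end{equation}
Let $j_0$ be the least integer with $2^{-\delta j_0}\le\alpha^2$, so that $j_0\le C\log(1/\alpha)$. We introduce the normalized angles
\[
s_j(t):=-1+\frac1{2\alpha}\int_0^t\gamma_j .
\]
By \eqref{gamma-bound} and \eqref{boot}, $|s_j|\le C_K$, and each $s_j$ has a limit as $t\uparrow T_\alpha$. In the following, $o(1)$ refers to $\alpha\to0$ for fixed $K$ and is uniform in $t$.

\begin{lemma}\label{le:Riccati}
For $t<T_\alpha$ the following assertions hold.
\begin{itemize}
\item[(a)] $|\gamma_j|\le C\alpha e^{-c_0t}$ for $j\le j_0$. Moreover, $\gamma_{j_0}=\alpha(g_\pm+o(1))$ and $s_{j_0}=-1+G_\pm/2+o(1)$.
\item[(b)] $|\ph(r,t)-\alpha s_j(t)|\le C_K\alpha^{3/2}$ for $j\ge j_0$ and $2^{-j-2}\le r\le2^{-j}$.
\item[(c)] For $j\ge j_0$ we have $\gamma_{j+1}=p_j\gamma_j+r_j$, where
\[
|p_j-1-\kappa\alpha s_j|\le C_K\alpha^{3/2},\qquad
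\|(r_j)\|_{\ell_2}\le C\eps\alpha,\qquad \|(r_j)\|_{\ell_1}\le C\alpha^2\|f\|_4 .
\]
\item[(d)] For $j\ge j_0$,
\[
\Big|s_{j+1}-s_j-\frac{\kappa\alpha}2(s_j^2-1)\Big|\le C_K\alpha^{3/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{F} and \eqref{split}, $F_j\le C\alpha e^{-c_0t}(2^{-\delta j}+\eps)$. Since $\eps j_0=o(1)$, Proposition~\ref{pro:scales}(a) gives the first bound, and also
\[
|\gamma_{j_0}-\gamma_i|\le C\alpha(2^{-\delta i}+\eps j_0),\qquad i\le j_0 .
\]
Proposition~\ref{pro:inertia} shows that $\|U-\alpha v\|_{H^1}\le C\eps\alpha$. The set $\{\nabla v(t):t\ge0\}$ is relatively compact in $L_2$, and $X\to{\rm id}$ in $W^1_\infty$. Hence $u/\alpha\to v$ in $H^1$, uniformly in $t$, and $\gamma_i(u)/\alpha\to\gamma_i(v)$ for each fixed $i$. We let $i\to\infty$ and use Lemma~\ref{le:linear}. The claim on $s_{j_0}$ follows by integration, using the exponential decay.

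(b) A particle of the interface that lies in $\overline{A_j}$ at time $t$ has been in $A_{j-1}\cup A_j\cup A_{j+1}$ at all earlier times. The angular velocity of the field $Ez$ is $\sin^2\theta$, which equals $1/2+O(\eps)$ on this part of the interface. By Proposition~\ref{pro:scales}(a) and (c), the polar angle of the particle satisfies
\[
\frac{d\theta}{dt}=\frac{\gamma_j}2+O\big(\eps^{1/2}|\gamma_j|+\eps^{-1/2}\alpha^2\|f\|_4\big).
\]
Initially $\theta=\pi/4-\alpha+O(\alpha^2)$. We integrate, using \eqref{boot} and \eqref{split}.

(c) By (b), $|\ph_j-\alpha s_j|\le C_K\alpha^{3/2}$. Proposition~\ref{pro:scales}(d) gives the recursion with $|r_j|\le CF_j$. The bounds on $(r_j)_{j\ge j_0}$ follow from \eqref{F}, \eqref{split} and the choice of $j_0$.

(d) We integrate (c) in time and divide by $2\alpha$. Since $\gamma_j=2\alpha s_j'$ and $s_j(0)=-1$, the main term is
\[
\kappa\alpha\int_0^ts_js_j'=\frac{\kappa\alpha}2\big(s_j(t)^2-1\big).
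\]
The errors are controlled by \eqref{boot} and \eqref{split}.
\end{proof}

Let $\omega=\alpha^{1/4}$. For small $\alpha$ the error in Lemma~\ref{le:Riccati}(d) is at most half of the main term whenever $\big||s_j|-1\big|\ge\omega$. If $s_i\ge1+\omega$ for some $i\ge j_0$, then $s_j$ increases without bound as $j\to\infty$, contrary to $|s_j|\le C_K$. If $s_j\le-2$, then $s_{j+1}\ge s_j$. All steps are of size $o(1)$, and $s_{j_0}\ge-C$. Hence
\begin{equation}\label{range}
-C\le s_j\le1+\omega,\qquad j\ge j_0,
\end{equation}
with $C$ independent of $K$. In the range $-9/10\le s_j\le1-\omega$ the sequence decreases by at least $c\alpha(1-s_j)$ in each step. Therefore, for $i\ge j_0$,
\begin{equation}\label{descent}
s_i\le1-\omega\quad\Longrightarrow\quad s_j\le-4/5\ \text{ for all } j\ge i+\alpha^{-2}.
\end{equation}
If even $s_i\le1-\eta$, this descent takes at most $C/\alpha$ steps, and afterwards $0<p_j\le1$. Thus
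\begin{equation}\label{product}
s_i\le1-\eta\quad\Longrightarrow\quad 0<\prod_{n\le k<j}p_k\le C\ \text{ for all } j\ge n\ge i .
\end{equation}

We now improve \eqref{boot}. Near the threshold the products of the $p_k$ are no longer bounded, and we use the sign of $\gamma_j$ instead.

\begin{lemma}\label{le:improve}
There is a constant $C_1$, independent of $K$, such that for small $\alpha$
\[
\sup_j\int_0^{T_\alpha}|\nabla u|_j\,dt\le C_1\alpha,\qquad X(t)\in\cX(C_1\alpha)\ \text{ for } t<T_\alpha .
\]
At a contact point of type 2, if $t_-\le t<T_\alpha$ and $s_k(t)>1/4$ for $j_0\le k<j$, then
\begin{equation}\label{growth}
\gamma_j(t)\ge\tfrac12\eta\alpha\,(1+\kappa\alpha/8)^{j-j_0}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Consider a point of type 1, or a point of type 2 at a time $t\le t_-$. Then $s_{j_0}\le1-\eta$ by \eqref{types} and Lemma~\ref{le:Riccati}(a). From Lemma~\ref{le:Riccati}(c) and \eqref{product} we get
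\[
|\gamma_j|\le C\big(\alpha e^{-c_0t}+\alpha^2\|f\|_4\big)\quad\text{for all } j .
\]
The time integral of the right-hand side is at most $C\alpha$.

(ii) Consider a point of type 2 at a time $t\ge t_-$. Then $\gamma_{j_0}\ge\frac34\eta\alpha$ and $s_{j_0}>1/4$. Let $n_*\le\infty$ be the first index after $j_0$ with $s_{n_*}\le1/4$, and put $\Pi_j=\prod_{j_0\le k<j}p_k$. For $j\le n_*$ we have $\Pi_j\ge(1+\kappa\alpha/8)^{j-j_0}$. The Cauchy-Schwarz inequality gives
\[
\frac{\gamma_j}{\Pi_j}=\gamma_{j_0}+\sum_{j_0\le n<j}\frac{r_n}{\Pi_{n+1}}
\ge\tfrac34\eta\alpha-C\alpha^{-1/2}\eps\alpha\ge\tfrac12\eta\alpha .
\]
This proves \eqref{growth}. For $j>n_*$ we start the recursion from $\gamma_{n_*}>0$ and use \eqref{product}. It follows that $\gamma_j\ge-C\alpha^2\|f\|_4$ for all $j\ge j_0$. By \eqref{range},
\[
\int_{t_-}^t|\gamma_j|\le\int_{t_-}^t\gamma_j+C\alpha^3
=2\alpha\big(s_j(t)-s_j(t_-)\big)+C\alpha^3\le C\alpha .
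\]

(iii) Together with Lemma~\ref{le:Riccati}(a), steps (i) and (ii) show that $\int_0^{T_\alpha}|\gamma_j|\le C\alpha$ for all $j$, with $C$ independent of $K$. Proposition~\ref{pro:scales}(b), \eqref{split} and \eqref{chain} complete the proof.
\end{proof}

\noindent
{\bf Proof of Theorem~\ref{th:main}:}
Part (III) is contained in Lemma~\ref{le:linear}. We fix $K\ge2C_1$ and let $\alpha$ be small.

(i) We claim that if $T_\alpha<t_+$, then at one of the contact points
\begin{equation}\label{critical}
s_j(T_\alpha)\ge1-\omega\quad\text{for all } j\ge j_0 .
\end{equation}
Otherwise each contact point has an index $i$ with $s_i(t)<1-\omega$ on some interval $(T_\alpha-t_0,T_\alpha)$. By \eqref{descent} and Lemma~\ref{le:Riccati}(b), there is $J$ such that $\ph_j(t)\le-3\alpha/4$ for $j\ge J$ on this interval. We may assume $t_0\le t_*(\alpha,J)$. By \eqref{split} there is $t_1\in(T_\alpha-t_0/2,T_\alpha)$ with $\|f(t_1)\|_2\le1$ and $t_0\|f(t_1)\|_4^4\le1$. Proposition~\ref{pro:local}, applied at $t_1$, extends the solution beyond $T_\alpha$. By Lemma~\ref{le:improve} and \eqref{decay}, condition \eqref{boot} remains valid for a while after $T_\alpha$. This contradicts the definition of $T_\alpha$.

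(ii) In case (I) we have $s_{j_0}\le1-\eta$ at both points and at all times. Hence $T_\alpha=\infty$ by (i). By \eqref{descent}, Corollary~\ref{co:Lip} applies with a fixed $J$, and \eqref{split} gives $\nabla u\in L_1(0,\infty;L_\infty)$. Uniqueness follows from Proposition~\ref{pro:local}.

(iii) In case (II), \eqref{range} and Lemma~\ref{le:Riccati}(a) show that $G\le4+o(1)$ on $[0,T_\alpha)$. Since there is a point of type 2, this implies $T_\alpha\le T+o(1)<t_+$. So \eqref{critical} holds at some contact point $P$. Taking $j=j_0$ we see that $P$ is of type 2 and that $T_\alpha\ge T-o(1)$.

For $t<T_\alpha$, \eqref{decay} and \eqref{chain} give $|\nabla X(t)-\nabla X_0|_j\le C(t,\alpha)2^{-\beta j}$. Thus $\nabla X(t)$ is of class $C^\beta$ on $\overline{\Omega_1^*}$ and agrees with $\nabla X_0$ at $P_\pm$. Together with Proposition~\ref{pro:local} this proves (a).

As $U$ is bounded, $X(t)$ converges uniformly to a bi-Lipschitz map as $t\uparrow T_\alpha$. By \eqref{range}, \eqref{critical} and Lemma~\ref{le:Riccati}(b), the limiting interface satisfies at $P$
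\[
|\ph(r,T_\alpha)-\alpha|\le\alpha\omega+C_K\alpha^{3/2}\le2\alpha^{5/4},\qquad 0<r\le2^{-j_0}.
\]
This is (b).

Fix $j>j_0$. By \eqref{critical}, the estimate \eqref{growth} holds at $P$ for all $t$ close to $T_\alpha$. Since $|\gamma_j|\le C\|\nabla u\|_\infty$ and $j$ is arbitrary, $\|\nabla u(t)\|_\infty\to\infty$. Finally, by \eqref{decay}, $\gamma_j(t)\to0$ as $j\to\infty$ for almost every $t<T_\alpha$. If $\|\nabla u\|_\infty$ were integrable on $(0,T_\alpha)$, dominated convergence would give $s_j(T_\alpha)\to-1$, contrary to \eqref{critical}. This proves (c).
\hfill$\square$

\medskip\noindent
{\bf Proof of Corollary~\ref{co:sigma}:}
Suppose that $\nabla u_k$ is bounded in $L_1(0,T_\alpha;L_\infty)$ along a subsequence. The flows are then uniformly bi-Lipschitz. So the lengths of the interfaces are bounded, and the right-hand side of \eqref{weak} tends to zero. By the compactness theorem for variable-density flows \cite[Section 2.3]{Li96}, along a further subsequence the indicator functions of the phases converge in $C([0,T_\alpha];L_1)$, and $u_k$ converges in $L_2(L_2)$. The limit satisfies the transport equation and \eqref{weak} with $\sigma=0$. By Fatou's lemma it is a Lipschitz solution on $[0,T_\alpha]$. This contradicts parts (a) and (c) of Theorem~\ref{th:main}\,(II).
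\hfill$\square$

\end{document}
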